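\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}

\title[Bombieri's theorem for stable limits]{Bombieri's theorem for stable limits\\ of surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $W$ is an irreducible Koll\'ar--Shepherd-Barron--Alexeev stable limit of surfaces of general type, then $|mK_W|$ is birational for all $m\ge 5$. This is Bombieri's optimal bound, and it does not involve the Cartier index of $W$. We also show that the smallest volume of an irreducible component of a stable limit is exactly $\frac1{78}$. It follows that $|mK_W|$ is birational for $m\ge 34$ on every stable limit, and we give a reducible limit on which $|20K_W|$ is not birational.
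\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a complex surface of general type. Bombieri~\cite{Bo} proved that $|mK_S|$ is birational for $m\ge5$, and the minimal surfaces with $K^2=1$ and $p_g=2$ show that $5$ cannot be replaced by $4$. The moduli space of surfaces of general type is compactified by \emph{stable surfaces}, that is, projective semi log canonical surfaces with ample canonical class~\cite{KSB,Al}. We call a stable surface \emph{smoothable} if it is the special fiber of a $\QQ$-Gorenstein family over a smooth curve whose other fibers are canonical models of surfaces of general type. We are interested in how much of Bombieri's theorem survives on these limits. Throughout, a linear system is called \emph{birational} if it embeds a dense open subset.

The known extensions of Bombieri's theorem are stated in terms of the Cartier index $I$ of $K_W$. Liu and Rollenske showed that $8IK_W$ is very ample on every stable surface~\cite{LR14}, and they recently improved this to $5IK_W$~\cite{LR26}. The index, however, is unbounded even among normal smoothable surfaces~\cite{LP}. A bound for birationality which is independent of $I$ exists by~\cite{HMX}, and explicit estimates on singular surfaces can be found in~\cite{La,Bie}. But a bound valid for all stable surfaces must be large. Indeed, Alexeev and Liu~\cite{AL} found a stable surface with $K^2=\frac1{48983}$, on which $|mK|$ cannot be birational for any $m\le 221$. Our first result is that for irreducible limits nothing is lost.

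\begin{Theorem}\label{five}
Let $W$ be an irreducible smoothable stable surface, not necessarily normal. Then $|mK_W|$ is birational for all $m\ge5$.
\end{Theorem}

It is not enough to assume that the singularities of $W$ are smoothable; see Remark~\ref{E4}.

A reducible limit may have components of small volume. Let $Y$ be a component of the normalization of $W$, and let $D\subset Y$ be the conductor. The \emph{volume} of this component is $(K_Y+D)^2$. J.~Liu and Shokurov~\cite[Theorem 1.4]{LS} proved that a log canonical pair with nonzero reduced boundary and ample log canonical class has volume at least $\frac1{462}$, which is sharp by~\cite{AL}. If the boundary contains a zero-dimensional log canonical center, then the sharp bound is $\frac1{42}$, by J.~Liu and Shao~\cite{LSh}. We find the sharp bound for the pairs that occur in limits.

\begin{Theorem}\label{volume}
Every component of a smoothable stable surface has volume at least $\frac1{78}$. There is a smoothable stable surface with a component of volume $\frac1{78}$.
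\end{Theorem}

In particular, a smoothable stable surface $W$ has at most $78K_W^2$ components. Both theorems rest on a lower bound for the degree of a moving curve, which also gives the following criterion.

\begin{Theorem}\label{criterion}
Let $(Y,D)$ be a projective log canonical surface pair with $D$ reduced, possibly zero, and $L=K_Y+D$ ample. If $m\ge4$ and
\[(2m-1)(m-3)\,L^2>25,\]
then $|mL-D|$ is birational.
\end{Theorem}

\begin{Cor}\label{all}
If $W$ is any smoothable stable surface, then $|mK_W|$ is birational for all $m\ge34$. There is a smoothable stable surface $W$ for which $|20K_W|$ is not birational.
\end{Cor}

Thus the optimal bound for reducible limits lies between $21$ and $34$. We do not determine it.

In Section~\ref{curves} we prove Theorem~\ref{criterion}. By a theorem of Reider type, a failure of birationality produces a moving curve of small degree. Such a curve must pass through singular points. This makes its self-intersection large, and the Hodge index theorem then bounds its degree from below. This leaves one case of Theorem~\ref{five}, namely $K_W^2=1$ and $m=5$, which we treat in Section~\ref{irreducible}. There we use the classification of T-singularities to show that the curve must pass through a $\frac14(1,1)$ singularity, and we finish with Noether's inequality. In Section~\ref{volumes} we prove the inequality in Theorem~\ref{volume}. The point is that the Riemann--Roch formula on a component of a limit has correction terms only along the conductor. Section~\ref{examples} contains the examples.

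\section{Moving curves of small degree}\label{curves}

We begin by recording the facts that we need about stable limits and about adjoint linear systems, and then prove Theorem~\ref{criterion}. We work over $\CC$ and use Mumford's intersection numbers on normal surfaces.

\subsection{Stable limits}\label{limits}

Let $W$ be a stable surface. Each component $(Y,D)$ of its normalization is a log canonical pair with $D$ reduced and $L=K_Y+D$ ample, and $D\neq0$ unless $W$ is normal. The normalization of the conductor carries an involution $\tau$ which preserves the different and is not the identity on any component. By~\cite[Proposition 5.8]{Ko13}, a section $s$ of $mL$ on the normalization descends to a section of $mK_W$ if and only if
\begin{equation}\label{descent}
\tau^*\mathrm{Res}(s)=(-1)^m\,\mathrm{Res}(s).
\end{equation}
In particular, a section of $mL-D$ on one component descends, once it is extended by zero to the others. Thus $|mK_W|$ is birational if $|mL-D|$ is birational on every component.

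Suppose that $W$ is smoothable. In a $\QQ$-Gorenstein family of semi log canonical surfaces over a smooth curve, the sheaves $\omega^{[m]}$ commute with base change~\cite[Proposition 2.79]{Ko23}. For $m\ge2$ they have no higher cohomology on $W$~\cite{Fu}. Therefore
\begin{equation}\label{plurigenera}
h^0(W,mK_W)=\chi(\OO_W)+\tbinom m2K_W^2\qquad(m\ge2).
\end{equation}
Here $K_W^2$ and $\chi(\OO_W)$ are the invariants of a minimal surface of general type. So they are positive integers and satisfy Noether's inequality $K_W^2\ge2\chi(\OO_W)-6$.

Each singularity of $Y\setminus D$ has a $\QQ$-Gorenstein deformation to Du Val singularities. By openness of versality, applied to equivariant deformations of the index one cover, it has a $\QQ$-Gorenstein smoothing. We call a pair $(Y,D)$ as in Theorem~\ref{criterion} \emph{admissible} if every singularity of $Y\setminus D$ has a $\QQ$-Gorenstein smoothing. The components of a smoothable stable surface are thus admissible.

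\subsection{The degree of a moving curve}

We use the following two theorems.

\begin{Theorem}[{\cite[Theorem 5.1]{Sa84}}]\label{vanishing}
If $N$ is a nef and big $\QQ$-divisor on a normal projective surface $Y$, then $H^i(Y,K_Y+\lceil N\rceil)=0$ for $i>0$.
\end{Theorem}

\begin{Theorem}[{\cite{Sa90,La}, \cite[Theorem 1.4]{En}}]\label{reider}
Let $N$ be a nef integral Weil divisor with $N^2>8$ on a normal projective surface $Y$. Suppose that two distinct smooth points $x$ and $y$ do not impose independent conditions on $|K_Y+N|$. Then there is an effective Weil divisor $B$, passing through $x$ or $y$, such that $(N-B)\cdot B\le2$ and $N-2B$ is big.
\end{Theorem}

We fix the following notation for the rest of the paper. Let $(Y,D)$ be as in Theorem~\ref{criterion} and put $v=L^2$. Let $\pi:X\to Y$ be the minimal resolution, with exceptional curves $E_i$, and let $D_X$ be the proper transform of $D$. Then
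\begin{equation}\label{pullback}
\pi^*L=K_X+D_X+\sum(1-\alpha_i)E_i,\qquad 0\le\alpha_i\le1.
\end{equation}
The matrix $M=(-E_i\cdot E_j)$ is positive definite, and the entries of $M^{-1}$ are nonnegative. Let $\mu_i$ be the $i$th diagonal entry of $M^{-1}$. If $E_i^2=-b_i$, then $\mu_i\ge1/b_i$. Intersecting~\eqref{pullback} with $E_i$ gives
\[0\ge 2p_a(E_i)-2+\alpha_ib_i.\]
Hence $\mu_i\ge\alpha_i/2$, and $E_i\simeq\PP^1$ whenever $\alpha_i>0$.

We call an irreducible curve $C\subset X$ \emph{moving} if it is not an isolated point of the Chow variety. A moving curve has $C^2\ge0$, and only countably many irreducible curves are not moving. For a moving curve $C$ we put
\[\bar C=\pi(C),\qquad\lambda=L\cdot\bar C,\qquad a_i=C\cdot E_i,\qquad\kappa=\Big(K_X+D_X+\sum E_i\Big)\cdot C.\]
Testing~\eqref{pullback} against a curve shows how often the curve must meet the exceptional locus. This device is applied to $(-1)$-curves in~\cite[Section 2]{Ra}. For moving curves it gives the following.

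\begin{Lemma}\label{moving}
For a moving curve $C$, the number $\kappa=\lambda+\sum a_i\alpha_i$ is a positive integer, and
\[\frac{\lambda^2}{v}\ \ge\ \bar C^2\ \ge\ C^2+\sum a_i^2\mu_i\ \ge\ C^2+\frac{\kappa-\lambda}2\ \ge\ \frac{1-\lambda}2.\]
\end{Lemma}

\begin{proof}
The formula for $\kappa$ follows from~\eqref{pullback}, and $\lambda>0$ because $L$ is ample. The first inequality is the Hodge index theorem. The second holds because $\bar C^2=C^2+a^{T}M^{-1}a$, where $a=(a_i)$. The third holds because $a_i^2\mu_i\ge a_i\alpha_i/2$.
\end{proof}

\begin{Lemma}\label{small}
Suppose that $n$ is a positive integer with $n^2v>8$, and that $|K_Y+nL|$ is not birational. Then there is a moving curve with $\lambda<nv/2$ and $n\lambda-\lambda^2/v\le2$.
\end{Lemma}

\begin{proof}
Let $\Sigma\subset Y$ be the image of the union of all irreducible curves which are not moving. It is a countable union of curves and points, and it contains the singular points. There are distinct points $x,y\notin\Sigma$ which do not impose independent conditions on $|K_Y+nL|$. Indeed, this is clear if the system is empty, and otherwise we take two such points in a very general fiber of the rational map that it defines.

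Let $B$ be the divisor given by Theorem~\ref{reider} for $N=nL$, and put $u=L\cdot B$. Since $nL-2B$ is big, we have $u<nv/2$. Since $B^2\le u^2/v$, we have $nu-u^2/v\le2$. A component of $B$ through $x$ or $y$ is the image of a moving curve with $\lambda\le u$. The function $u\mapsto nu-u^2/v$ is increasing for $u\le nv/2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Put $n=m-1$ and $\lambda_0=\frac5{2n+1}$. Then $mL-D=K_Y+nL$, and the hypothesis says that
\[\frac{\lambda_0^2}v<\frac{n-2}{2n+1}=\frac{1-\lambda_0}2.\]
By Lemma~\ref{moving}, every moving curve has $\lambda>\lambda_0$. Moreover,
\[n\lambda_0-\frac{\lambda_0^2}v>\frac{5n-(n-2)}{2n+1}=2.\]
The maximum of $nu-u^2/v$ is $n^2v/4$, so $n^2v>8$. This function is increasing for $u\le nv/2$, so no curve as in Lemma~\ref{small} exists.
\end{proof}

\section{Irreducible limits}\label{irreducible}

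The goal of this section is to prove Theorem~\ref{five}. The main case is $K_W^2=1$ and $m=5$, and it requires two lemmas.

\subsection{A local estimate}

We write $[b_1,\dots,b_r]$ for a chain of smooth rational curves with self-intersections $-b_1,\dots,-b_r$. By~\cite[Section 3]{KSB}, a cyclic quotient singularity with a $\QQ$-Gorenstein smoothing is either Du Val or is resolved by a \emph{T-chain}. The T-chains are obtained from $[4]$, $[3,3]$ and $[3,2,\dots,2,3]$ by repeatedly replacing $[b_1,\dots,b_r]$ with $[b_1+1,b_2,\dots,b_r,2]$ or $[2,b_1,\dots,b_{r-1},b_r+1]$.

\begin{Lemma}\label{local}
Let $(Y,D)$ be admissible, and suppose that $0<\alpha_i<1$ and $\mu_i<\frac56\alpha_i$. Then $\pi(E_i)\notin D$, and $E_i$ is the first curve of one of the following chains, which is the whole fiber over $\pi(E_i)$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc}
&[4]&[3,3]&[5,2]&[6,2,2]&[7,2,2,2]\\ \hline
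\alpha_i&1/2&1/2&1/3&1/4&1/5\\
\mu_i&1/4&3/8&2/9&3/16&4/25
\end{array}
\]
\end{Lemma}

\begin{proof}
Let $Y'$ be obtained from $X$ by contracting all the $E_j$ with $j\ne i$, and let $E'$ and $D'$ be the images of $E_i$ and $D_X$. Then $E'^2=-1/\mu_i$ and $(K_{Y'}+D'+(1-\alpha_i)E')\cdot E'=0$. By adjunction, the different on $E_i\simeq\PP^1$ satisfies
\[\deg\mathrm{Diff}(D')=2+(K_{Y'}+D'+E')\cdot E'=2-\frac{\alpha_i}{\mu_i}<\frac45.\]
The different is effective, and its coefficient at a point is less than $1$ only if $(Y',D'+E')$ is purely log terminal there. In that case $D'$ avoids the point, the point is a cyclic quotient singularity of some order $q\ge1$ whose chain meets $E_i$ at one end, and the coefficient is $1-\frac1q$; see~\cite[Theorem 3.36]{Ko13} and~\cite[Theorem 4.15]{KM}.

It follows that $D'$ is disjoint from $E'$, and that $E'$ contains at most one singular point of $Y'$, of order $q\le4$. So $\pi(E_i)\notin D$, and the fiber over it is one of
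\[[b],\quad[b,2],\quad[b,3],\quad[b,2,2],\quad[b,4],\quad[b,2,2,2].\]
The singularity is not Du Val, because $\alpha_i<1$. The T-chains of these shapes are the five listed. If the singularity has order $\Delta$, then $\mu_i=q/\Delta$ and $\alpha_i=(q+1)/\Delta$, which gives the table.
\end{proof}

\subsection{Pairs of volume one}

\begin{Lemma}\label{quarter}
Let $(Y,D)$ be admissible with $v=1$, and suppose that $|5L-D|$ is not birational. Then there are a fibration $f:X\to\PP^1$ with general fiber $C$, and a section $E$ of $f$, with the following properties.
\begin{enumerate}
\item $E$ is the exceptional curve over a $\frac14(1,1)$ singularity of $Y\setminus D$, and all other $E_i$ lie in fibers of $f$.
\item $\pi^*L\equiv2C+\frac12E$.
\item Either $C$ is elliptic and $D=0$, or $C$ is rational and $D_X\cdot C=2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
\textbf{Step 1: the fibration.} Lemma~\ref{small} with $n=4$ gives a moving curve $C$ with $\lambda\le2-\sqrt2$. By Lemma~\ref{moving}, we have $\lambda^2\ge C^2+\frac12(\kappa-\lambda)$. This forces
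\begin{equation}\label{range}
C^2=0,\qquad\kappa=1,\qquad\tfrac12\le\lambda\le2-\sqrt2,\qquad0<\sum a_i\alpha_i=1-\lambda\le\tfrac12.
\end{equation}
A moving curve with $C^2=0$ is a fiber of a fibration $f$, and we replace $C$ by a general fiber. Some $E_i$ with $\alpha_i>0$ is horizontal, so the base of $f$ is $\PP^1$.

In Steps 2--4 we assume that no horizontal $E_i$ is the exceptional curve over a $\frac14(1,1)$ singularity of $Y\setminus D$, and we derive a contradiction.

\textbf{Step 2: two Zariski decompositions.} Put $N=4\pi^*L$, and let $s=1$ or $2$. The divisor $N-sC$ is big, because $(N-sC)^2=16-8s\lambda>0$ and $(N-sC)\cdot N>0$. Let
\[N-sC=P_s+Z_s\]
be its Zariski decomposition, with $P_s$ nef. Put $A_s=sC+Z_s$ and $t_s=N\cdot A_s$. We have $16-t_s=N\cdot P_s\ge P_s^2\ge16-8s\lambda$, and so
\[4s\lambda\le t_s\le8s\lambda.\]
By the Hodge index theorem,
\begin{equation}\label{PC}
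sP_s\cdot C=P_s\cdot A_s=t_s-A_s^2\ge t_s-\frac{t_s^2}{16}.
\end{equation}
For $s=2$ we have $4\le t_2\le12$, so the right-hand side is at least $3$. Hence
\begin{equation}\label{two}
\lceil P_2\rceil\cdot C\ge2.
\end{equation}

\textbf{Step 3: rounding.} We claim that
\begin{equation}\label{three}
\lceil P_1\rceil\cdot C\ge3.
\end{equation}
This is clear if $P_1\cdot C>2$. Otherwise, \eqref{PC} and $t_1<8$ give $t_1\le8-4\sqrt2$, and then
\begin{equation}\label{ZC}
Z_1\cdot C=4\lambda-P_1\cdot C\le t_1-P_1\cdot C\le\frac{t_1^2}{16}\le6-4\sqrt2<\frac{10}{29}.
\end{equation}
By~\eqref{pullback} and $\kappa=1$, we have
\[\lceil P_1\rceil\cdot C=4-\Big\lfloor 4\sum\alpha_iE_i+Z_1\Big\rfloor\cdot C.\]
Let $G$ be a horizontal curve and let $c$ be its coefficient in $Z_1$. Put $\alpha=\alpha_i$ if $G=E_i$, and $\alpha=0$ if $G$ is not exceptional. It suffices to show that
\begin{equation}\label{floor}
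\lfloor4\alpha+c\rfloor\le\tfrac{29}5c,
\end{equation}
since then the integer $\lfloor 4\sum\alpha_iE_i+Z_1\rfloor\cdot C$ is at most $\frac{29}5Z_1\cdot C<2$.

By~\eqref{ZC} we have $c<\frac{10}{29}$, so~\eqref{floor} holds if $\alpha=0$. Suppose that $G=E_i$ and $\alpha>0$. Then $\alpha\le\frac12$ by~\eqref{range}. Let $\mathbf c$ be the vector of coefficients of the $E_j$ in $Z_1$. Since $P_1$ is nef, $(C+Z_1)\cdot E_j\le0$ for all $j$. Thus $M\mathbf c\ge a$ entrywise, and so $\mathbf c\ge M^{-1}a$. In particular, $c\ge\mu_i$.

If $\mu_i\ge\frac56\alpha$, then $4\alpha+c\le\frac{29}5c$, as desired. Otherwise Lemma~\ref{local} applies. The chain $[4]$ is excluded by assumption, and $[3,3]$ is excluded because $\frac38>\frac{10}{29}$. For the other three chains we have $4\alpha+c<2$. If moreover $4\alpha+c\ge1$, then the table gives
\[c\ge\max(\mu_i,\,1-4\alpha)\ge\tfrac3{16}>\tfrac5{29}.\]
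This proves~\eqref{floor}, and hence~\eqref{three}.

\textbf{Step 4: lifting sections.} Let $C_1$ and $C_2$ be distinct smooth fibers. By Theorem~\ref{vanishing}, the restriction map
\[H^0\big(X,K_X+\lceil P_s\rceil+sC\big)\longrightarrow\bigoplus_{j=1}^sH^0\big(C_j,K_{C_j}+\lceil P_s\rceil|_{C_j}\big)\]
is surjective. By~\eqref{three}, the system with $s=1$ embeds the general fiber. By~\eqref{two}, the system with $s=2$ separates any two general fibers. Since $\lceil P_s\rceil+sC\le\lceil N\rceil$, both push forward to subsystems of $|K_Y+4L|=|5L-D|$. So $|5L-D|$ is birational, a contradiction.

\textbf{Step 5: conclusion.} We have shown that the exceptional curve $E$ over some $\frac14(1,1)$ singularity of $Y\setminus D$ is horizontal. It has $\alpha=\frac12$, so~\eqref{range} gives $E\cdot C=1$ and $\lambda=\frac12$. All the inequalities in Lemma~\ref{moving} are now equalities. Thus $C$ meets no other $E_i$, and $L\equiv2\bar C$. Since $\pi^*\bar C=C+\frac14E$, this proves (1) and (2).

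If $C$ has genus $g$, then $\kappa=1$ reads $2g+D_X\cdot C=2$. Every component of $D_X$ is disjoint from $E$ and has positive degree on $\pi^*L$, so it is horizontal by (2). This proves (3).
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem~\ref{five}]
Let $(Y,D)$ be the normalization of $W$. Then $v=K_W^2$ is a positive integer. Theorem~\ref{criterion} shows that $|mL-D|$ is birational if $m\ge6$, or if $m=5$ and $v\ge2$. So we may assume that $m=5$, that $v=1$, and that Lemma~\ref{quarter} applies. By~\eqref{plurigenera} and Noether's inequality,
\begin{equation}\label{P2}
2\le h^0(W,2K_W)\le4.
\end{equation}

\textbf{Case I.} Suppose that $C$ is elliptic and $D=0$, so that $W=Y$. Let $Z\in|2K_W|$. The divisor $2\pi^*K_W-2K_X-E$ is vertical. So the restriction of $\pi^*Z$ to a general fiber $C$ is an effective integral divisor which is linearly equivalent to the point $E\cap C$, and hence equal to it. Thus $\pi^*Z=E+V$, where $V$ is an effective vertical $\QQ$-divisor with $V\equiv4C$. By Zariski's lemma, $V=\sum c_jf^*(p_j)$ with $\sum c_j=4$.

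The component of $f^*(p_j)$ which meets $E$ has multiplicity one. It is not exceptional, because $E$ is a connected component of the exceptional locus. So $c_j$ is a coefficient of $Z$, and is therefore an integer. This gives $h^0(W,2K_W)\ge h^0(\PP^1,\OO(4))=5$, contradicting~\eqref{P2}.

\textbf{Case II.} Suppose that $C$ is rational and $D_X\cdot C=2$. A component of a fiber which is disjoint from $E$ has degree zero on $\pi^*L$. It is therefore exceptional, and has nonnegative degree on $K_X$. In a reducible fiber, the component meeting $E$ has multiplicity one and degree at least $-1$ on $K_X$. Since $K_X\cdot C=-2$, there are no reducible fibers. Thus $X=\mathbb F_4$ and
\[Y=\PP(1,1,4),\qquad L=\OO(2),\qquad D\in|\OO(8)|.\]
Here $D$ is a nodal curve which avoids the vertex. Its normalization $D^\nu$ is a double cover of $\PP^1$. Let $\iota$ be the covering involution.

Suppose that $\tau=\iota$. The space $H^0(Y,L)=H^0(X,K_X+D_X)$ has dimension $3$. By the residue theorem on the fibers of $f$, the residues of its elements are anti-invariant under $\iota$. So they descend to $W$ by~\eqref{descent}. Their products span a $5$-dimensional subspace of $H^0(W,2K_W)$, contradicting~\eqref{P2}.

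Therefore $\tau\ne\iota$, and we show that $|5K_W|$ is birational. Let $p$ and $p'$ be the points of $D$ on a general fiber $C$. Then $p$ is different from $\tau(p)$, $p'$ and $\tau(p')$. Let $T\subset D^\nu$ be the preimage of the nodes. It is the different, so it is preserved by $\tau$. We have
\[5L|_{D^\nu}-T=K_{D^\nu}+4L|_{D^\nu},\]
and $4L$ has degree at least $8$ on each component of $D^\nu$. So this line bundle has a section $u$ which is nonzero at $p$ and vanishes at $\tau(p)$, $p'$ and $\tau(p')$. Then $u-\tau^*u$ is an anti-invariant section of $5L|_{D^\nu}$ which vanishes on $T$, and so it is a section of $\OO_D(5L)$. By Theorem~\ref{vanishing} it lifts to a section $s$ of $5L$, which descends to $W$ by~\eqref{descent}. We have $s(p)\ne0$ and $s(p')=0$. In the same way we find $s'$ with $s'(p)=0$ and $s'(p')\ne0$.

The sections of $5L-D=\OO(2)$ also descend, and they separate the fibers of $f$. Let $s''$ be a general one, regarded as a section of $5L$. It vanishes at $p$ and $p'$, but not on $C$. Hence $s$, $s'$ and $s''$ restrict to linearly independent sections of $\lfloor5\pi^*L\rfloor|_C=\OO_{\PP^1}(2)$. So $|5K_W|$ embeds the general fiber of $f$ and separates fibers, which completes the proof.
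\end{proof}

\begin{Remark}\label{E4}
Case I does occur if $W$ is not smoothable. Let $X$ be an elliptic surface with irreducible fibers and a section $E$ with $E^2=-4$, over $\PP^1$, and let $W$ be obtained by contracting $E$ (compare~\cite{FS}). This is a stable surface with $K^2=1$ whose only singularity is of type $\frac14(1,1)$. We have $\lfloor5\pi^*K_W\rfloor=10C+2E$, which has degree two on the elliptic curve $C$. So $|5K_W|$ is not birational. Together with Theorem~\ref{criterion}, this shows that the optimal bound for irreducible stable surfaces with $K^2\ge1$ is $6$.
\end{Remark}

\section{The volume of a component}\label{volumes}

In this section we prove the inequality in Theorem~\ref{volume}. A normal smoothable surface has $K^2\ge1$, so it is enough to prove the following.

\begin{Theorem}\label{bound}
If $(Y,D)$ is admissible and $D\ne0$, then $v\ge\frac1{78}$.
\end{Theorem}

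\subsection{Riemann--Roch}

By the classification of log canonical pairs~\cite[Theorem 4.15]{KM}, the curve $D$ is nodal, and each of its points is of one of three types.
\begin{enumerate}
\item[(a)] A node of $D$. Here $L$ is Cartier.
\item[(b)] A quotient of $(\CC^2,\{x=0\})$ by the group of $r$th roots of unity, acting on $(x,y)$ with weights $(e,1)$, where $\gcd(e,r)=1$. The different has coefficient $1-\frac1r$.
\item[(c)] A dihedral point. This is the quotient of a point of type (a) by an involution which exchanges the branches of $D$ and negates a generator of $L$. The different has coefficient $1$. Over this point, the fractional part of $\pi^*L$ is half the sum of two disjoint $(-2)$-curves.
\end{enumerate}
We attach to $(Y,D)$ a \emph{basket} of fractions $\beta_i\in(0,1)$, with denominators $r_i$ in lowest terms, located at points $p_i\in D$. A point of type (b) with $r\ge2$ contributes $e'/r$, where $ee'\equiv1\pmod r$. A point of type (c) contributes two copies of $\frac12$. We refer to the list of the $r_i$ on a connected component $D'$ of $D$ as its \emph{signature}.

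Taking invariants in the local models shows that
\[Q_m:=\OO_Y(mL)/\OO_Y(mL-D)\simeq\omega_D^{\otimes m}\Big(\sum\big\lfloor m(1-\tfrac1{r_i})\big\rfloor p_i\Big).\]
Thus, for each connected component $D'$ of $D$,
\begin{align}
L\cdot D'&=-2\chi(\OO_{D'})+\sum_{p_i\in D'}\big(1-\tfrac1{r_i}\big),\label{LD}\\
\chi_m(D'):=\chi(Q_m|_{D'})&=(1-2m)\chi(\OO_{D'})+\sum_{p_i\in D'}\big\lfloor m(1-\tfrac1{r_i})\big\rfloor.\label{chim}
\end{align}
Put $h(m)=\chi(Y,mL-D)$. Then $h(1)=\chi(\OO_Y)$. For $m\ge2$, Theorem~\ref{vanishing} shows that $h(m)=h^0(Y,mL-D)$ and that every section of $Q_m$ lifts to a section of $mL$.

\begin{Lemma}\label{RR}
If $(Y,D)$ is admissible, then for all $m\ge1$,
\[h(m+1)-h(m)=mv+\chi(\OO_D)-\sum\{m\beta_i\}.\]
In particular, $v\equiv\sum\beta_i\pmod\ZZ$.
\end{Lemma}

\begin{proof}
The Riemann--Roch theorem for normal surfaces~\cite{Bl} gives
\[h(m)=\chi(\OO_Y)+\tbinom m2v-\tfrac{m-1}2\,L\cdot D+\sum_p\delta_p(m).\]
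The correction $\delta_p(m)$ depends only on the analytic germ of $Y$ at $p$ and on the local class of $mL-D=K_Y+(m-1)L$. It vanishes if $(m-1)L$ is Cartier at $p$.

Suppose that $p\notin D$. By Looijenga~\cite[Appendix]{Lo}, a given smoothing of an isolated singularity is induced by a flat projective family whose special fiber has no other singularity. We apply this to a $\QQ$-Gorenstein smoothing of $p$. The numbers $K^2$, $\chi(\OO)$ and $\chi(mK)$ are constant in the family, by the base change result quoted in Section~\ref{limits}. Hence $\delta_p(m)=0$.

At a point of type (a) we also have $\delta_p(m)=0$. At a point of type (b), the pullback of $mL-D$ to $\CC^2$ is generated by $x\,(dx\wedge dy/x)^{m}$, which has weight $e+m$. By~\cite[Section 8]{Re},
\[\delta_p(m)=\frac1r\sum_{\zeta^r=1,\ \zeta\ne1}\frac{\zeta^{e+m}-1}{(1-\zeta^e)(1-\zeta)}.\]
Substituting $\eta=\zeta^e$, we obtain
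\[\delta_p(m+1)-\delta_p(m)=-\frac1r\sum_{\eta^r=1,\ \eta\ne1}\frac{\eta^{1+me'}}{1-\eta}=\frac{r-1}{2r}-\Big\{\frac{me'}r\Big\}.\]
At a point of type (c), the surface $Y$ is log terminal, so $\delta_p(m)=\frac12F\cdot(F+K_X)$, where $F$ is the part of $\lceil(m-1)\pi^*L\rceil-(m-1)\pi^*L$ lying over $p$. This is $0$ for odd $m$ and $-\frac12$ for even $m$. Thus $\delta_p(m+1)-\delta_p(m)=2\big(\frac14-\{\frac m2\}\big)$.

Adding these contributions and using~\eqref{LD} gives the formula. The last statement is the case $m=1$.
\end{proof}

\subsection{Two lemmas}

\begin{Lemma}\label{pencil}
If $h^0(Y,jL)\ge2$ for some $1\le j\le6$, then $v\ge\frac1{78}$.
\end{Lemma}

\begin{proof}
A general member of $|jL|$ contains the image of a moving curve, and this curve has $\lambda\le jv$. Lemma~\ref{moving} gives $j^2v\ge\lambda^2/v\ge\frac12(1-jv)$. Hence $v\ge\frac1{j(2j+1)}\ge\frac1{78}$.
\end{proof}

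The next lemma recovers information on the basket from finitely many values of $h$, in the manner of the basket calculus of Chen and Chen for threefolds~\cite{CC}.

\begin{Lemma}\label{thirteen}
Let $(Y,D)$ be admissible with $\chi(\OO_Y)=\chi(\OO_D)=1$. Then $h(k)>0$ for some $k$ with $2\le k\le13$.
\end{Lemma}

\begin{proof}
Suppose that $h(2)=\dots=h(13)=0$. Since $h(1)=1$, Lemma~\ref{RR} with $m=1$ gives $\sum\beta_i=v+2$. For $0<t<1$ put
\[G(t)=\#\{i:\beta_i\ge t\}-2.\]
This function is nonincreasing and at least $-2$. Lemma~\ref{RR} becomes
\[h(m+1)-h(m)=1-2m+\sum_i\lfloor m\beta_i\rfloor=-1+\sum_{j=1}^{m-1}G(j/m).\]
Let $S_n$ be the sum of the $G(j/n)$ over all $0<j<n$ prime to $n$. For $2\le m\le12$, the sum of the $S_n$ over the divisors $n>1$ of $m$ is $1$. Hence
\[S_2=S_3=S_5=S_7=1,\qquad S_4=S_8=S_9=S_{12}=0,\qquad S_6=S_{10}=-1.\]
We use these equations in turn, together with the monotonicity of $G$.
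\begin{itemize}
\item $S_2$ gives $G(\frac12)=1$. Then $S_6$ forces $G(\frac16)=1$ and $G(\frac56)=-2$. So $G=1$ on $[\frac16,\frac12]$ and $G=-2$ on $[\frac56,1)$.
\item $S_3$ and $S_4$ give $G(\frac23)=0$ and $G(\frac34)=-1$.
\item $S_{10}$ gives $G(\frac1{10})+G(\frac7{10})=0$. This forces $G(\frac1{10})=1$ and $G(\frac7{10})=-1$. So $G=1$ on $[\frac1{10},\frac12]$, and $G(\frac57)=-1$.
\item $S_7$ gives $G(\frac47)=1$, and so $G(\frac59)=1$.
\item $S_9$ gives $G(\frac79)=-2$, and so $G(\frac45)=-2$.
\item $S_5$ gives $G(\frac35)=1$, and so $G(\frac7{12})=1$.
\end{itemize}
But then $S_{12}=G(\frac1{12})+G(\frac5{12})+G(\frac7{12})+G(\frac{11}{12})\ge1+1+1-2=1$, a contradiction.
\end{proof}

\subsection{Proof of the bound}

\begin{proof}[Proof of Theorem~\ref{bound}]
Suppose that $v<\frac1{78}$. Since sections of $Q_4$ and $Q_6$ lift to $Y$, Lemma~\ref{pencil} gives
\begin{equation}\label{atmostone}
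h^0(Q_4)\le1,\qquad h^0(Q_6)\le1.
\end{equation}

\textbf{Step 1: each connected component $D'$ of $D$ is a tree of rational curves.} If $\chi(\OO_{D'})<0$, then $\chi_4(D')\ge7$ by~\eqref{chim}. If $\chi(\OO_{D'})=0$, then the signature of $D'$ is nonempty because $L\cdot D'>0$, and so $\chi_4(D')\ge2$. Both contradict~\eqref{atmostone}. Hence $\chi(\OO_{D'})=1$.

By~\eqref{LD}, the signature of $D'$ satisfies $\sum(1-\frac1{r_i})>2$. So it has at least three entries, and $L\cdot D'\ge\frac1{42}$. From~\eqref{chim} we read off the following.
\begin{itemize}
\item $\chi_6(D')\ge1$, unless the signature is $(2,4,5)$ or $(2,5,5)$.
\item $\chi_4(D')\ge1$, unless the signature is $(2,3,r)$ or $(3,3,r)$ for some $r$.
\end{itemize}

\textbf{Step 2: $D$ is connected.} Otherwise, \eqref{atmostone} shows that $D$ has exactly two connected components: $D_1$ of signature $(2,4,5)$ or $(2,5,5)$, and $D_2$ of signature $(2,3,r)$ or $(3,3,r)$. A nonzero section of $Q_6$ supported on $D_2$ lifts to a nonzero section of $6L-D_1$. Likewise, $4L-D_2$ has a nonzero section. Therefore
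\[L\cdot D_1\le6v<\tfrac1{13},\qquad L\cdot D_2\le4v<\tfrac2{39}.\]
So $D_1$ has signature $(2,4,5)$ and degree $\frac1{20}$, which gives $v\ge\frac1{120}$. The signature of $D_2$ is $(2,3,7)$ or $(2,3,8)$.

By Lemma~\ref{RR}, the denominator of $v$ in lowest terms is $420$ in the first case and $120$ in the second. Since $\frac1{120}\le v<\frac1{78}$, the first case is impossible, and in the second $v=\frac1{120}$. But then the effective class $6L-D_1$ has degree zero, so $6L\sim D_1$. This gives $L\cdot D_2=0$, a contradiction. Hence $D$ is connected and $\chi(\OO_D)=1$.

\textbf{Step 3: $\chi(\OO_Y)=1$.} We have $K_Y\cdot L=v-L\cdot D<0$. So $H^2(\OO_Y)=0$, and $X$ is birationally ruled. By the Leray spectral sequence, $H^1(\OO_Y)$ is the kernel of $H^1(\OO_X)\to H^0(R^1\pi_*\OO_X)$. If $X$ is rational, we are done.

Otherwise, $X$ is ruled over a curve $\Gamma$ of positive genus. Since $\pi^*L$ is positive on a general fiber and $K_X$ is negative on it, \eqref{pullback} shows that some component of $D_X+\sum E_i$ dominates $\Gamma$. By Step 1, it is one of the $E_i$. The map $H^1(\OO_X)=H^1(\OO_\Gamma)\to H^1(\OO_{E_i})$ is then injective, so again $H^1(\OO_Y)=0$.

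\textbf{Step 4: conclusion.} By Lemma~\ref{thirteen}, $kL-D$ is effective for some $k\le13$. Thus $L\cdot D\le13v<\frac16$. By~\eqref{LD}, the signature of $D$ is one of
\[(2,3,r),\qquad(2,4,r)\text{ with }r\le11,\qquad(2,5,r)\text{ with }r\le7,\qquad(3,3,r)\text{ with }r\le5.\]
By Lemma~\ref{RR}, $v$ is a positive multiple of $1/\mathrm{lcm}(r_1,r_2,r_3)$. So this least common multiple exceeds $78$, which leaves only $(2,3,r)$ with $r\ge14$. In this case Lemma~\ref{RR} gives
\[h(7)=h(6)+6v+1-\{6\beta_3\}>0.\]
Hence $7v\ge L\cdot D\ge\frac16-\frac1{14}=\frac2{21}$. This gives $v\ge\frac2{147}>\frac1{78}$, a contradiction.
\end{proof}

\section{Limits with small components}\label{examples}

We first give a way to realize a pair as a component of a limit. It is a variant of Pinkham's construction of sweeping out the cone~\cite{Pi}. We then apply it to two pairs.

\begin{Prop}\label{realize}
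Let $(Y,D)$ be a purely log terminal projective surface pair. Suppose that $D$ is an irreducible ample curve, that $Y\setminus D$ is smooth, and that $K_Y+D$ is ample. Then $(Y,D)$ is a component of the normalization of a smoothable stable surface.
\end{Prop}

\begin{proof}
Every point of $D$ is of type (b). Let $t$ be the coordinate on $\mathbb A^1$. Let $\mathcal V\to Y\times\mathbb A^1$ be the relative Proj of the algebra whose part of degree $k$ is $\sum_{j=0}^kt^{k-j}\OO(-jD)$. Locally, $\mathcal V$ is the quotient of the blowup of $\CC^3$ along $x=t=0$ by the $r$th roots of unity. The two charts have coordinates $(x,y,t/x)$ and $(x/t,y,t)$, with weights $(e,1,-e)$ and $(e,1,0)$. So the fiber over $t=0$ is a reduced semi log canonical surface $Y\cup P$, where $P$ is ruled over $D$ and $Y\cap P=D$. We have $K_{\mathcal V}|_Y=K_Y+D$.

Let $\mathcal D=\{x/t=0\}$ be the proper transform of $D\times\mathbb A^1$. It is disjoint from $Y$. For sufficiently divisible $k$, the sheaf $\OO(k\mathcal D)$ is generated by the rational functions $1$ and $t^kg$ with $g\in H^0(Y,kD)$, and its restriction to $\mathcal D$ is ample over $\mathbb A^1$. Since $D$ is ample, the only complete curves disjoint from $\mathcal D$ are those in $Y$. So a multiple of $\mathcal D$ defines a projective contraction $\mathcal V\to\mathcal V'$ over $\mathbb A^1$, which maps $Y$ to a point $o$ and is an isomorphism elsewhere.

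Away from $Y$, the singularities of $\mathcal V$ are products of cyclic quotient surface singularities with the $t$-line. Resolving them minimally, on both $\mathcal V$ and $\mathcal V'$, gives a contraction $\mathcal U\to\mathcal U'$ such that $\mathcal U\setminus Y$ is smooth over $\mathbb A^1$. Let $H$ be the pullback of an ample divisor on $\mathcal U'$. Since $K_{\mathcal U}|_Y$ is ample, $K_{\mathcal U}+lH$ is ample over $\mathbb A^1$ for $l\gg0$.

Let $\mathcal W\to\mathcal U$ be the double cover branched over a member of $|2lH|$ which is disjoint from $Y$ and has smooth fiber over $t=0$. Then $K_{\mathcal W}$ is the pullback of $K_{\mathcal U}+lH$. So the fiber of $\mathcal W$ over $0$ is a stable surface, and the nearby fibers are smooth with ample canonical class. The cover is pulled back from $\mathcal U'$ and is \'etale over $o$. Therefore the special fiber contains two copies of $(Y,D)$.
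\end{proof}

\begin{proof}[Proof of Theorem~\ref{volume}]
By Theorem~\ref{bound} and Proposition~\ref{realize}, it remains to find a pair as in Proposition~\ref{realize} with volume $\frac1{78}$.

On the Hirzebruch surface $\mathbb F_2$, let $\sigma$ be the negative section, and let $R$ be the bisection
\[y^2=x(x-1)^2,\]
where $x$ is the coordinate on the base. This curve is irreducible, rational and disjoint from $\sigma$, and $R^2=8$. Its only singularity is a node over $x=1$, and it is simply tangent to the fiber $T$ over $x=\infty$.

Blow up the point of tangency twice along $R$. This produces a $(-2)$-curve $A$ and a $(-1)$-curve $D_X$, which meets $A$, $T$ and $R$ in three distinct points. Next blow up the node, and then blow up five more times along one of its branches. This produces a chain $F_1,\dots,F_6$ in which $F_1,\dots,F_5$ are $(-2)$-curves, and $R$ meets each of $F_1$ and $F_6$ once. The resulting surface $X$ has Picard number $10$, and on it $T^2=-2$ and $R^2=8-2-4-5=-3$. It contains the three disjoint chains
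\[A=[2],\qquad T+\sigma=[2,2],\qquad R+F_1+\dots+F_5=[3,2,2,2,2,2],\]
of orders $2$, $3$ and $13$, and $D_X$ meets the first curve of each.

Contracting these nine curves gives a projective surface $Y$ of Picard number one. If $D$ is the image of $D_X$, then $(Y,D)$ is purely log terminal and $Y\setminus D$ is smooth. We compute
\[D^2=-1+\tfrac12+\tfrac23+\tfrac6{13}=\tfrac{49}{78},\qquad(K_Y+D)\cdot D=1-\tfrac12-\tfrac13-\tfrac1{13}=\tfrac7{78}.\]
Thus $D$ is ample, $K_Y+D\equiv\frac17D$, and $(K_Y+D)^2=\frac1{78}$.
\end{proof}

\begin{Remark}
In this example $Y\setminus D$ is a rational homology disk, and it is the Milnor fiber of the smoothing at the point $o$ in the proof of Proposition~\ref{realize}. Weighted homogeneous singularities with such smoothings were studied and classified in~\cite{SSW,BS}.
\end{Remark}

\begin{proof}[Proof of Corollary~\ref{all}]
For $m\ge34$ we have $(2m-1)(m-3)\ge2077>25\cdot78$. By Theorems~\ref{volume} and~\ref{criterion}, $|mL-D|$ is birational on every component, and so $|mK_W|$ is birational.

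For the second statement, let
\[Y=\{x^2+y^3+z^7+w^{42}=0\}\subset\PP(21,14,6,1),\qquad D=\{w=0\}.\]
This pair is familiar from the stable replacement of the singularity $x^2+y^3+z^7=0$; see~\cite{GPSZ}. We have $K_Y\sim0$ and $L=D=\OO_Y(1)$. By Proposition~\ref{realize}, $(Y,D)$ is a component of a smoothable stable surface $W$. A section of $20K_W$ restricts on $Y$ to a polynomial of degree $20$, which cannot involve $x$. So $|20K_W|$ does not separate the points exchanged by $x\mapsto-x$.
\end{proof}

\end{document}
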